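\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SW}{{\mathcal{W}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\Op}{{\mathcal{O}p}}
\newcommand{\std}{{\operatorname{std}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Engel}{{\mathfrak{Engel}}}
\newcommand{\FEngel}{{\mathcal{F}\mathfrak{Engel}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Local Engel torsion and the $h$-principle for Engel structures}
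\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Engel torsion can be created over a small disc by a compactly supported homotopy of Engel structures. We deduce that Engel structures satisfy the parametric and relative $h$-principle, with no overtwistedness assumption. In particular, we obtain a short proof of the $h$-principle of del Pino and Vogel.
\end{abstract}

\maketitle

\section{About this paper}

An \emph{Engel structure} on a $4$-manifold $M$ is a plane field $\SD$ such that $\SE=[\SD,\SD]$ has rank $3$ and $[\SE,\SE]=TM$. It determines a flag of distributions and two bundle isomorphisms. Such data, with no differential condition imposed, form a \emph{formal Engel structure}. The $h$-principle is concerned with the resulting inclusion
\[ \Engel(M)\longrightarrow\FEngel(M). \]

For open manifolds this map is a weak homotopy equivalence, by Gromov \cite{gr}. For closed manifolds, Vogel \cite{vo} constructed an Engel structure whenever $M$ is parallelizable, and Casals, P\'erez, del Pino and Presas \cite{cppp} proved surjectivity on homotopy groups. Classification theorems followed for prolongations with large turning number \cite{dp}, for loose families \cite{cpp}, and for families containing an overtwisted disc \cite{dpv}. A recent account of $h$-principles for distributions is given in the introduction of \cite{jz}.

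The theorem of del Pino and Vogel \cite{dpv} is relative both in the domain and in the parameter. Their proof is the only one we know of. It performs Engel--Lutz twists along surfaces transverse to $\SD$, replicates the overtwisted disc, and brings a copy of it into each top cell of a fine triangulation.

We give a shorter proof by showing that the overtwisted disc is not needed. The twisting it supplies can be produced on the spot, by a homotopy inside a Darboux chart. This also settles the question, left open in the papers above, of whether the inclusion is always a weak homotopy equivalence.

\subsection{Outline of the paper}

As usual, $\Op(A)$ stands for an unspecified neighborhood of $A$.

\subsubsection*{Creating and sliding turns}

A plane field containing a coordinate direction $\partial_t$ is the same as a family of curves in $\NS^2$, parametrized by $t$. It is easy to arrange that a formal Engel structure is genuine outside of disjoint boxes, in which each curve moves along a great circle but may backtrack. The backtracking can be removed if the curve makes enough complete turns beforehand.

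In Section~\ref{sec:create} we create such turns over a small open set. The main observation is that a Darboux chart has a frame, coming from the harmonic oscillator, in which all but one of the plane fields with constant coefficients are contact. In this frame, a generic regular homotopy of curves yields Engel structures if it is performed slowly enough. In Section~\ref{sec:slide} we show that complete turns can be slid along the curves of any Engel structure. Section~\ref{sec:hPrinciple} combines these two facts.

\subsubsection*{Statement of the main results}

\begin{theorem}\label{thm:main}
Let $M$ be a smooth $4$-manifold, which may be non-compact and may have boundary. Let $K$ be a compact CW-complex and $A\subset M\times K$ a closed subset. Every family $\SD_0\colon K\to\FEngel(M)$ that is genuine on $\Op(A)$ is homotopic, relative to $\Op(A)$, to a family $\SD_1\colon K\to\Engel(M)$.
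\end{theorem}

The main theorem of \cite{dpv} is a special case. In its statement, a \emph{certificate of overtwistedness} is a locally trivial family of compact $4$-balls $\Delta_k\subset M$ on which $\SD_0(k)$ is genuine and isomorphic to a certain model. The model plays no role for us.

\begin{corollary}[{\cite[Theorem 1.1]{dpv}}]\label{cor:OT}
Let $M$ be as above, $U\subset M$ a closed set with connected complement, and $K'\subset K$ a pair of compact CW-complexes. Assume that $\SD_0\colon K\to\FEngel(M)$ is genuine on $\Op(U)\times K$ and on $M\times\Op(K')$, and has a certificate of overtwistedness $(\Delta_k)_{k\in K}$ in $M\setminus U$.

Then $\SD_0$ is homotopic to a family of Engel structures, by a homotopy that is constant at $(p,k)$ whenever $k\in\Op(K')$ or $p\in\Op(U)\cup\Delta_k$.
\end{corollary}

\begin{corollary}\label{cor:whe}
The inclusion $\Engel(M)\to\FEngel(M)$ is a weak homotopy equivalence.
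\end{corollary}

What we actually prove is the foliated version, Theorem~\ref{thm:foliated}.

\subsubsection*{Relation to earlier work}

The proof quotes two classical $h$-principles, which are stated in Subsection~\ref{ssec:standard}. It uses no result of \cite{cppp,cpp,dpv}, but it borrows several ideas.

The description of Engel structures by spherical curves is from \cite{cppp}. The plan of first applying McDuff's theorem \cite{mcd} and then repairing an angular function with extra turns is that of \cite{dpv}, and the circles inserted in Section~\ref{sec:slide} are a variant of the \emph{Engel torsion} defined there. Creating and moving loops on convex curves goes back to Little \cite{li} and Saldanha \cite{sa}, and was applied to Engel structures in \cite{dp,cpp}. In those arguments some loops must be present from the start. Our frame is left-invariant on the universal cover of the group of Euclidean motions of the plane, which carries one of the contact circles of Geiges and Gonzalo \cite{gg}. The disjoint transversals in Subsection~\ref{ssec:reduction} are chosen as in plug constructions \cite{wi}.

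The new ingredients are the creation of turns where there were none, and the way they are moved across inflection points.

\section{Definitions and standard results}

\subsection{Engel structures}

To treat parameters, we work on a manifold $X$ without boundary that carries a foliation $\SF$ with $4$-dimensional leaves. Distributions are smooth and tangent to $\SF$, and the words Engel and contact are meant leafwise.

A hyperplane field $\SE\subset T\SF$ is \textbf{even-contact} if the Lie bracket $\Lambda^2\SE\to T\SF/\SE$ vanishes nowhere. The kernel of this form is a line field $\SW$, and flows along $\SW$ preserve $\SE$. If $\SE=[\SD,\SD]$ for an Engel structure $\SD$, then $\SW\subset\SD$.

\begin{definition}
A \textbf{formal Engel structure} is a complete flag $\SW\subset\SD\subset\SE\subset T\SF$ with isomorphisms
\[ \det(\SD)\cong\SE/\SD,\qquad \det(\SE/\SW)\cong T\SF/\SE. \]
It is \textbf{genuine} on an open set if $\SD$ is Engel there and the other data are those induced by the Lie bracket. It is \textbf{prepared} if $\SE$ is even-contact with kernel $\SW$ and the second isomorphism is induced by the Lie bracket.
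\end{definition}

Positive functions form a convex set, so it suffices to keep track of the two isomorphisms up to positive factors. The first one is then an orientation of $\SE$. As in \cite{dpv}, formal structures on $M$ carry the $C^0$-topology and genuine ones the $C^2$-topology.

\subsection{Two classical $h$-principles}\label{ssec:standard}

The first one is due to Smale \cite{sm}; see also \cite[8.2.1]{em}.

\begin{theorem}\label{thm:smale}
Suppose that two immersed arcs in $\NS^2$ agree near their ends, and that their lifts to the unit tangent bundle are homotopic with fixed ends. Then they are regularly homotopic relative to a neighborhood of the ends.
\end{theorem}

The second one is a special case of Gromov's theorem on ample relations, \cite[2.4.3]{gr} or \cite[18.4.1]{em}. A \emph{principal subspace} consists of the $1$-jets of sections at a point that have a given value and a given derivative along a given tangent hyperplane.

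\begin{theorem}\label{thm:gromov}
Consider an open first order relation for sections of a fiber bundle. Assume that its complement in each principal subspace is empty, is everything, or is an affine subspace of codimension $2$. Then every formal solution that is holonomic near a closed set $A$ is homotopic, relative to $\Op(A)$, to a holonomic one.
\end{theorem}

We recall how it applies to even-contact structures.

\begin{lemma}[McDuff \cite{mcd}]\label{lem:mcduff}
A formal Engel structure that is genuine near a closed set $A\subset X$ is homotopic, relative to $\Op(A)$, to a prepared one.
\end{lemma}

\begin{proof}
The line field $\SW$ and the second isomorphism amount to a nowhere vanishing form $\omega\colon\Lambda^2\SE\to T\SF/\SE$. At each point, the bracket of a hyperplane field with given value is a surjective affine function of its $1$-jet. Hence $(\SE,\omega)$ lifts to a formal solution of the even-contact relation, holonomic near $A$.

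Along a principal subspace with hyperplane $\ker\theta$, the bracket changes by the forms $\theta|_\SE\wedge\eta$, where $\eta\colon\SE\to T\SF/\SE$ is linear. These make up a vector space of dimension $0$ or $2$, so Theorem~\ref{thm:gromov} applies. We carry the line field $\SD/\SW\subset\SE/\SW$ and the orientation of $\SE$ along the resulting homotopy of $(\SE,\omega)$.
\end{proof}

\subsection{Families of curves}

Let $B\subset\R^3\times\R^d$ be an open set or a closed ball, where $\R^d$ is a space of parameters. A \textbf{band} over $B$ is a set
\[ \{(b,t)\in B\times\R \mid a_-(b)\le t\le a_+(b)\} \]
with $a_-<a_+$ smooth. It is foliated by fixing the parameter. A \textbf{family of curves} is a smooth map $H$ from a band to $\R^3\setminus\{0\}$. We view $H$ as a $t$-dependent vector field on $B$, and associate to it the plane field $\langle\partial_t,H\rangle$. With dots denoting $t$-derivatives, put
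\[ \kappa=\det(H,\dot H,\ddot H),\qquad \mu=\det(H,\dot H,[H,\dot H]). \]

\begin{lemma}[\cite{cppp}]\label{lem:curves}
The plane field $\langle\partial_t,H\rangle$ is Engel if and only if $(\kappa,\mu)$ vanishes nowhere. Moreover, $\mu(b,t)\neq0$ if and only if $H(\cdot,t)$ and $\dot H(\cdot,t)$ span a contact structure near $b$.
\end{lemma}

\begin{proof}
One bracket gives $\langle\partial_t,H,\dot H\rangle$, and further brackets among these three fields add $\ddot H$ and $[H,\dot H]$. The second claim is the definition of a contact structure.
\end{proof}

In this case we call $H$ an \textbf{Engel family}. An \textbf{Engel homotopy} is a smooth path of Engel families that is constant outside of a compact subset of the interior of the band.

Multiplying $H$ by a nowhere vanishing function does not alter the plane field. Reparametrizing the curves, smoothly in $b$, is a change of coordinates. We use both operations freely. In particular, the curves of an Engel family can be taken to be unit speed curves in $\NS^2$, and then $\kappa$ is their geodesic curvature.

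\begin{definition}
An Engel family is \textbf{flat} on a band if its curves run along great circles there. It \textbf{winds $m$ times} on the band if, in addition, each of these arcs has length greater than $2\pi m$.
\end{definition}

Neither notion depends on the frame used for $\R^3$, since linear isomorphisms preserve planes and complete turns in them.

\subsection{Flow boxes}

Fix a prepared formal Engel structure on $X$. A \textbf{flow box} is a foliation chart $B\times[0,1]\subset X$ in which $\SW=\langle\partial_t\rangle$, where $B\subset\R^3\times\R^d$ is a closed ball. In it $\SE=\SW\oplus\xi$, for a contact structure $\xi$ on $B$. Choose an orthonormal frame $e_1,e_2$ of $\xi$ such that $\partial_t,e_1,e_2$ is positive for $\SE$. Then
\[ \SD=\langle\partial_t,\ \cos(c)e_1+\sin(c)e_2\rangle \]
for some \textbf{angular function} $c\colon B\times[0,1]\to\R$. The structure is genuine exactly where $\dot c>0$. Any deformation of $c$ supported in the interior is a homotopy of prepared structures.

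\section{Creating turns}\label{sec:create}

Throughout this section $m$ is a positive even integer.

\subsection{A homotopy of curves}

\begin{lemma}\label{lem:gamma}
There is a smooth family $\gamma_s\colon\R\to\R^3$, $s\in[0,1]$, such that:
\begin{itemize}
\item[(a)] $\gamma_s$ and $\dot\gamma_s$ are everywhere linearly independent,
\item[(b)] $\gamma_s(t)=(1,t,0)$ if $s=0$ or $|t|\ge1$,
\item[(c)] $\gamma_1$ lies in $\R^2\times\{0\}$ and its polar angle increases by more than $2\pi m$ on $[-1,1]$,
\item[(d)] the first component $u$ of $\gamma_s$ satisfies $(u,\dot u,\ddot u)\neq0$ for all $(s,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\gamma_1$ by adding to the polar angle of $\gamma_0$ a non-decreasing function that goes from $0$ to $2\pi m$ within $[-1/2,1/2]$. Project both curves to $\NS^2$. Their lifts to the unit tangent bundle $\SO(3)$ differ by the $m$-th power of a loop, which is trivial in $\pi_1(\SO(3))=\Z/2$. Theorem~\ref{thm:smale} gives a regular homotopy between them. Multiplied by $\sqrt{1+t^2}$, it satisfies (a)--(c).

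Outside of the open rectangle $(0,1)\times(-1,1)$, the vectors $\gamma_s$ and $\dot\gamma_s$ span $\R^2\times\{0\}$, so $(u,\dot u)\ne0$. Thus (d) can only fail on a compact subset of the open rectangle. Let $\psi$ be compactly supported in the open rectangle and equal to $1$ on a neighborhood $O$ of this subset. Add $\psi\cdot(v_0+v_1t+v_2t^2)$ to $u$. For small $v\in\R^3$ this preserves (a)--(c), and it preserves (d) outside of $O$. At a point $(s,t)\in O$, condition (d) fails for exactly one $v$, which depends smoothly on $(s,t)$. These values have measure zero in $\R^3$, so we can avoid them.
\end{proof}

\subsection{Turns in a Darboux chart}

The standard Engel structure $\ker(dy-z\,dx)\cap\ker(dz-w\,dx)$ on $\R^4$ is given by the family of curves
\[ H_\std=\partial_x+z\partial_y+w\partial_z, \]
parametrized by $w$. Both the structure and the $w$-direction are preserved by the maps
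\begin{align*}
\delta_\lambda(x,y,z,w)&=(\lambda x,\lambda^3y,\lambda^2z,\lambda w),\\
S_\varepsilon(x,y,z,w)&=(x,\varepsilon y,\varepsilon z,\varepsilon w),\\
T_f(x,y,z,w)&=(x,y+f(x),z+f'(x),w+f''(x)),
\end{align*}
where $\lambda,\varepsilon>0$ and $f$ is a smooth function.

\begin{proposition}\label{prop:create}
There is an Engel homotopy of $H_\std$, supported in $(-\frac12,\frac12)^4$, whose final family winds $m$ times on $U_0\times[-\frac12,\frac12]$ for some open neighborhood $U_0\subset(-\frac12,\frac12)^3$ of the origin.
\end{proposition}

\begin{proof}
On $\R^3$, with points $b=(x,y,z)$, consider the frame
\[ Y_1=\partial_x+z\partial_y-y\partial_z,\qquad Y_2=\partial_z,\qquad Y_3=\partial_y. \]
Its brackets are
\[ [Y_1,Y_2]=-Y_3,\qquad [Y_3,Y_1]=-Y_2,\qquad [Y_2,Y_3]=0. \]
We write vectors and compute determinants in this frame. We parametrize the curves by $t=w+y$, so that $H_\std=Y_1+tY_2=\gamma_0(t)$.

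Given a function $\sigma\colon\R^3\to[0,1]$, consider the family
\[ H^\sigma(b,t)=\gamma_{\sigma(b)}(t). \]
Suppose first that $\sigma$ is constant, and put $\nu=\gamma_\sigma\times\dot\gamma_\sigma\neq0$. Then $[H^\sigma,\dot H^\sigma]=-\nu_2Y_2-\nu_3Y_3$, so
\[ \kappa=\nu\cdot\ddot\gamma_\sigma,\qquad \mu=-\nu_2^2-\nu_3^2. \]
If $\mu=0$, then $\nu=(\nu_1,0,0)$. This forces $u=\dot u=0$, and therefore $\kappa=\nu_1\ddot u\ne0$ by (d). By compactness, $|(\kappa,\mu)|$ has a positive lower bound for $\sigma\in[0,1]$ and $|t|\le1$.

For non-constant $\sigma$ the formula for $\kappa$ is the same, and the bracket acquires the additional term
\[ d\sigma(H^\sigma)\,\partial_s\dot\gamma-d\sigma(\dot H^\sigma)\,\partial_s\gamma. \]
This is bounded by a fixed multiple of $\max_i|Y_i\sigma|$, and it vanishes for $|t|\ge1$. Hence $H^\sigma$ is Engel whenever the three functions $Y_i\sigma$ are uniformly small enough.

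Let $\chi\colon\R\to[0,1]$ be supported in $(-1,1)$ and equal to $1$ near $0$, and set
\[ \sigma_s(b)=s\,\chi(|b|/R),\qquad s\in[0,1]. \]
The derivatives of the Euclidean norm $|b|$ along $Y_1,Y_2,Y_3$ are $x/|b|$, $z/|b|$, $y/|b|$. Thus $|Y_i\sigma_s|\le\max|\chi'|/R$, and for large $R$ the families $H^{\sigma_s}$ form an Engel homotopy of $H_\std$. It is supported in the compact set $\{|b|\le R,\ |w+y|\le1\}$. For $s=1$ and $b$ near $0$ the curve is $\gamma_1$. We conclude by using $\delta_\lambda$ to shrink this compact set into $(-\frac12,\frac12)^4$.
\end{proof}

\begin{remark}
The term $-y\partial_z$ in $Y_1$ is essential. Without it one finds $\mu=-\nu_3^2$. Then $\kappa=\mu=0$ amounts to two conditions instead of three, and a homotopy of curves cannot avoid it by general position.
\end{remark}

\subsection{Layers}

Next we create turns over a prescribed compact set. They will be located at different heights over different parts of it.

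\begin{proposition}\label{prop:layers}
Let $B$ be a closed ball, $C\subset\Int B$ a compact set, and $H$ a flat Engel family on $B\times[0,a]$. Then there are
\begin{itemize}
\item smooth functions $a>a_0>a_1>\dots>a_n>0$ on $B$,
\item open sets $U_1,\dots,U_n\subset\Int B$ covering $C$, some possibly empty, and
\item an Engel homotopy of $H$ supported in $\{a_n<t<a_0\}$,
\end{itemize}
such that the final family winds $m$ times on $\{a_j\le t\le a_{j-1}\}$ over $U_j$, for every $j$.
\end{proposition}

\begin{proof}
It suffices to find, for each $b_0\in C$, a neighborhood $V$ of $b_0$ such that the conclusion holds with $V$ in place of $C$ for \emph{arbitrarily small} $a$. Indeed, we can then cover $C$ by finitely many such sets and treat them in turn, each time below all the layers used so far.

\emph{Step 1: coordinates.} The curves of $H$ lie in the planes of a contact structure $\xi$ on $B$. Choose leafwise coordinates $(x',u,v)$ centered at $b_0$ with $H(\cdot,0)=\partial_{x'}$ and $\xi(b_0)=\ker du$. Then $\xi=\ker(du+x\,dv)$ for a function $x$ vanishing at $b_0$, and the contact condition says $\partial x/\partial x'\neq0$. So $x$, $y=u+xv$ and $z=v$ are leafwise coordinates, in which $\xi=\ker(dy-z\,dx)$ and $H(\cdot,0)$ is a multiple of $\partial_x+z\partial_y$.

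For small $t$, therefore, $H$ is a multiple of $\partial_x+z\partial_y+w\partial_z$, where $w(b,0)=0$ and $\dot w\neq0$. Changing the signs of $y$ and $z$ if necessary, we have $\dot w>0$. After applying $\delta_\lambda$ with $\lambda$ large, the chart contains $[-3,3]^3\times P$, where $P$ is a compact neighborhood of the parameter value $k_0$ of $b_0$. After reparametrizing the curves, $t=w$ over this set for small $t$. There our family is $H_\std$.

\emph{Step 2: an arrangement in $\R^4$.} Let $U_0$ be as in Proposition~\ref{prop:create}, and choose an integer $N$ with $[-2/N,2/N]^3\subset U_0$. Number the cosets of $\Z^2$ in $(\frac1N\Z)^2$ by $j=1,\dots,N^2$. For each $(\alpha,\beta)$ in the $j$-th coset, take the image of the homotopy from Proposition~\ref{prop:create} under $T_f$, where
\[ f(x)=\alpha+\beta x+jx^2/2. \]
This copy is supported in the layer $|w-j|<\frac12$, over the set
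\begin{equation}\label{e:base}
\{|x|<\tfrac12,\ |y-f(x)|<\tfrac12,\ |z-f'(x)|<\tfrac12\}\supset T_f(U_0).
\end{equation}
For two copies in the same layer these sets are disjoint. Indeed, the functions $f'$ differ by a non-zero integer if the values of $\beta$ differ, and otherwise the functions $f$ do. So all the homotopies can be run at once, and each one produces $m$ turns in its layer over $T_f(U_0)$.

The sets $T_f(U_0)$ cover the slab $\{|x|\le N^{-3}\}$. To see this, given $(x,y,z)$ in the slab, choose first $\beta$ with $|z-\beta|\le1/N$ and then $\alpha$ with $|y-\alpha-\beta x|\le1/N$. Since $j|x|\le1/N$, both $|y-f(x)|$ and $|z-f'(x)|$ are at most $2/N$.

\emph{Step 3: compression.} Apply $S_\varepsilon$ to the whole arrangement. This preserves the slab and moves the layers into $\{0<w<\varepsilon(N^2+1)\}$. Keep only the finitely many copies for which $S_\varepsilon T_f(U_0)$ meets
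\[ V_0=\{|x|<N^{-3},\ |y|<1,\ |z|<1\}. \]
The image of the set \eqref{e:base} under $S_\varepsilon$ lies within $O(\varepsilon)$ of the segment
\[ \{(x,\varepsilon\alpha+\varepsilon\beta x,\varepsilon\beta)\mid |x|\le\tfrac12\}, \]
uniformly in $(\alpha,\beta)$. For the copies we kept, this segment comes within $O(\varepsilon)$ of $V_0$, so its slope $\varepsilon\beta$ is at most $1+O(\varepsilon)$ in absolute value. These copies therefore lie over $(-3,3)^3$ if $\varepsilon$ is small.

Finally, let $\psi\colon P\to[0,1]$ be supported in $\Int P$ and equal to $1$ on an open neighborhood $P'$ of $k_0$. For the parameter value $k$, run the homotopy up to time $\psi(k)$. The set $V=V_0\times P'$ does not depend on $\varepsilon$, so it has the required property.
\end{proof}

\section{Sliding turns}\label{sec:slide}

The turns created in one layer must be brought past the layers above it, where the curves are no longer flat.

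\begin{proposition}\label{prop:slide}
Let $H$ be an Engel family on a band $\{a_-\le t\le a_+\}$ over an open set $U$, and let $C\subset U$ be compact. Assume that $H$ is flat near $\{t=a_+\}$ and winds $m$ times on some band $\{a_-\le t\le a'\}$ over $U$.

Then $H$ is Engel homotopic to a family that winds $m$ times on some band $\{a''\le t\le a_+\}$ over a neighborhood of $C$.
\end{proposition}

\begin{proof}
We cut out $m$ turns and reinsert them, as a circle traversed $m$ times, at a point that moves up the curve.

\emph{Step 1: a piecewise smooth homotopy.} Regard the curves as unit speed curves in $\NS^2$, defined for $0\le t\le\ell(b)+2\pi m$. Then
\[ G(b,t)=H(b,t+2\pi m),\qquad 0\le t\le\ell(b), \]
is an Engel family that agrees with $H$ near $t=0$. Let $\Omega$ be the open set of points near which $G$ is flat. It contains both ends of the band, so there are smooth functions $0<\tau_0<\tau_1<\ell$ on $U$ with
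\[ \{t\le\tau_0\}\cup\{t\ge\tau_1\}\subset\Omega. \]
Let $\chi\colon U\to[0,1]$ be compactly supported and equal to $1$ near $C$. We treat the homotopy time $s\in[0,1]$ as one more parameter, write $p=(b,s)$, and set
\[ \tau=(1-s\chi)\tau_0+s\chi\tau_1,\qquad \widetilde G(p,r)=G(b,\tau(p)+r). \]
The family $\widetilde G$ is Engel. Let $(\kappa_0(p),\mu_0(p))\neq0$ be the value of its pair $(\kappa,\mu)$ at $r=0$.

Let $r\mapsto\Gamma(p,r)$ be the unit speed circle in $\NS^2$ that has the position and velocity of $\widetilde G(p,\cdot)$ at $r=0$, and whose geodesic curvature is $\kappa_0(p)^3$. Going around it $m$ times takes time $L(p)=2\pi m(1+\kappa_0^6)^{-1/2}$. Define
\[ F(p,t)=\begin{cases}
G(b,t), & 0\le t\le\tau,\\
\Gamma(p,t-\tau), & \tau\le t\le\tau+L,\\
G(b,t-L), & \tau+L\le t\le\ell+L.
\end{cases} \]
If $(b,\tau(p))\in\Omega$, we have only prolonged an arc of a great circle by $m$ turns, and $F$ is smooth over a neighborhood of $p$. The remaining points $p$ form a compact subset $\Sigma$ of $\{0<s\chi<1\}$. Where $s\chi=0$ we have $F=H$. Where $s\chi=1$, the family $F$ winds $m$ times on $\{t\ge\tau_1\}$.

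\emph{Step 2: the three pieces are Engel.} Only $\Gamma$ needs checking. Its curvature is $\kappa_0^3$, so by Lemma~\ref{lem:curves} it suffices to consider a point $p_0$ with $\kappa_0(p_0)=0$. At such a point $\kappa_0^3$ vanishes together with its differential. Hence, for each $r$, the plane field $\langle\Gamma,\dot\Gamma\rangle(\cdot,r)$ has the same $1$-jet at $p_0$ as it would have if all the circles were great circles. In that case it would be the plane field $\langle\widetilde G,\partial_r\widetilde G\rangle(\cdot,0)$. The latter is contact at $p_0$ because $\mu_0(p_0)\neq0$. The contact condition depends only on the $1$-jet, so $\Gamma$ is Engel.

\emph{Step 3: smoothing.} Near the first seam use the coordinate $r=t-\tau$, and near the second one use $r=t-\tau-L$. In either case $F$ equals $\widetilde G$ on one side of $\{r=0\}$ and $\Gamma$ on the other. Thus $F$, $\dot F$ and all their derivatives in $p$ are continuous, and the one-sided limits of $(\kappa,\mu)$ at $r=0$ are
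\[ (\kappa_0,\mu_0)\quad\text{and}\quad(\kappa_0^3,\mu_0). \]
The segment joining these two points misses the origin. So, if $\rho_\varepsilon\ge0$ is a mollifier in the variable $r$, then $\rho_\varepsilon*(\kappa,\mu)$ stays bounded away from zero on compact sets as $\varepsilon\to0$.

Consider the smooth family $F_\varepsilon=\rho_\varepsilon*F$. The maps $F_\varepsilon$, $\dot F_\varepsilon$ and their derivatives in $p$ converge locally uniformly to those of $F$. Moreover $\ddot F_\varepsilon=\rho_\varepsilon*\ddot F$, with $\ddot F$ locally bounded. Now $\kappa$ is linear in $\ddot F$, and $\mu$ does not involve $\ddot F$. Hence the pair $(\kappa,\mu)$ of $F_\varepsilon$ differs from $\rho_\varepsilon*(\kappa,\mu)$ by an error that tends to zero locally uniformly. It follows that $F_\varepsilon$ is Engel on any given compact set once $\varepsilon$ is small.

Let $\psi(p,r)$ be a cut-off function equal to $1$ near $\Sigma\times\{0\}$, with compact support in $\{0<s\chi<1\}$ and close to the seam. Replace $F$ by $F+\psi\cdot(F_\varepsilon-F)$. Near $\Sigma\times\{0\}$ this is $F_\varepsilon$. Elsewhere $F$ is smooth and the change is $C^2$-small. So the result is smooth and Engel for small $\varepsilon$.

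Having done this at both seams, we precompose the curves with diffeomorphisms $[0,\ell+2\pi m]\to[0,\ell+L]$. We choose these to depend smoothly on $p$, to be translations near both ends, and to be the identity where $L=2\pi m$. This gives the required Engel homotopy, with $a''=\tau_1$.
\end{proof}

\begin{remark}
Engel torsion is defined in \cite{dpv} with the osculating circle, using a vector field adapted to the hypersurface. Here $\partial_t$ is prescribed, and the hypersurface $\{t=\tau\}$ may cross arbitrary inflection points. With the osculating circle, $d\kappa_0$ would enter the contact condition in Step 2. This is the reason for the cube.
\end{remark}

\section{$h$-principle for Engel structures}\label{sec:hPrinciple}

\subsection{Setup}

We will derive Theorem~\ref{thm:main} from the following statement.

\begin{theorem}\label{thm:foliated}
Let $X$ be a manifold without boundary, $\SF$ a foliation with $4$-dimensional leaves, and $A\subset X$ a closed set. Every formal Engel structure on $\SF$ that is genuine on $\Op(A)$ is homotopic, relative to $\Op(A)$, to a genuine one.
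\end{theorem}

By Lemma~\ref{lem:mcduff} we may assume that the structure is prepared. A \textbf{shell} is a flow box whose angular function satisfies $\dot c>0$ near the boundary. The theorem follows at once from Propositions~\ref{prop:reduction} and~\ref{prop:extension}.

\subsection{Reduction to shells}\label{ssec:reduction}

\begin{proposition}\label{prop:reduction}
After a homotopy of prepared structures relative to $\Op(A)$, the structure is genuine outside of a locally finite collection of pairwise disjoint shells in $X\setminus A$.
\end{proposition}

\begin{proof}
Let $Z\subset X\setminus A$ be the closed set where the structure is not genuine. Call $B\times\{1\}$ the \emph{lid} of the flow box $B\times[0,1]$. We first cover $Z$ by flow boxes with disjoint lids.

Start with a sequence of flow boxes in $X\setminus A$, locally finite in $X$, and with compact subsets of their interiors that cover $Z$. We replace these boxes, one after another, by finitely many smaller ones. Let $B\times[0,1]$ be the current box and $Z'$ its compact subset. The lids chosen so far are compact, transverse to $\SW$, and finite in number, so they meet each segment $\{b\}\times[0,1]$ in a finite set. For each $b$ in the projection of $Z'$ we can therefore find a height $h<1$ above all of $Z'$, and a ball $B'\subset B$ around $b$, such that $B'\times\{h\}$ misses these lids. The interiors of finitely many of the boxes $B'\times[0,h]$ cover $Z'$. We perturb their heights to make them distinct.

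This produces a locally finite sequence of flow boxes $Q_i\cong B_i\times[0,1]$ with pairwise disjoint lids. Choose compact sets $Z_i\subset\Int Q_i$ covering $Z$. Then choose $h_i<1$ such that the boxes $Q_i'=B_i\times[h_i,1]$ are pairwise disjoint and $Q_i'\cap Z_i=\emptyset$.

For $i=1,2,\dots$ in turn, add a function $\Lambda\chi(b)g(t)$ to the current angular function of $Q_i$. Here $\chi\ge0$ is supported in $\Int B_i$ and $g$ is supported in $(0,1)$. We require $\chi\dot g>0$ on $Z_i$, and $\dot g\ge0$ outside of a compact subset of $(h_i,1)$. For a large constant $\Lambda$ the structure becomes genuine on $Z_i$. It can cease to be genuine only within a compact subset of $\Int Q_i'$.

By local finiteness these steps combine to a homotopy. At its end, the structure is genuine outside of a union of compact subsets of the sets $\Int Q_i'$. Since the $Q_i'$ are disjoint, they are shells.
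\end{proof}

\subsection{Extension}

\begin{proposition}\label{prop:extension}
The formal Engel structure on a shell is homotopic, relative to a neighborhood of the boundary, to a genuine one.
\end{proposition}

\begin{proof}
Let $B\times[0,1]$ be the shell, with contact structure $\xi$ and angular function $c_0$. Choose $a\in(0,1)$ and a compact set $C\subset\Int B$ such that $\dot c_0(b,t)>0$ whenever $t\le a$ or $b\notin C$. Choose an even $m>0$ such that $c_0(b,1)-c_0(b,a)>-2\pi m$ for all $b\in B$.

Apply Proposition~\ref{prop:layers} on $B\times[0,a]$, and call the resulting family $H'$. Choose compact sets $C_j\subset U_j$ covering $C$. We claim that, for $j=0,\dots,n$, the shell is homotopic, relative to a neighborhood of its boundary, to a formal Engel structure with the following properties.
\begin{itemize}
\item[(i)] On $B\times[0,a]$ it is genuine, and it is given by a family of curves that equals $H'$ on $\{t\le a_j\}$.
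\item[(ii)] Near $B\times[a,1]$ it differs from the original structure only in its angular function $c_j$, and $c_j(b,1)-c_j(b,a)>-2\pi m$.
\item[(iii)] $\dot c_j>0$ on $\{b\}\times[a,1]$ if $b\notin C$ or $b\in C_1\cup\dots\cup C_j$.
\end{itemize}
The case $j=0$ is what we have already. The case $j=n$ is the proposition.

Assume the claim for $j-1$. By (i) and (ii), Proposition~\ref{prop:slide} applies to the band $\{a_j\le t\le a\}$ over $U_j$ and the compact set $C_j$. After this Engel homotopy, the family winds $m$ times on a band $\{a''\le t\le a\}$ over an open neighborhood $V$ of $C_j$, where $a''>a_j$.

Nothing has changed near $t=a$, so these arcs lie in $\xi$ and turn in the positive direction. Thus, on the band $\{a''\le t\le1\}$ over $V$, the structure has the original $\SW$ and $\SE$. It is described there by an angular function $c$ that extends $c_{j-1}|_{V\times[a,1]}$, and $\dot c>0$ for $t\le a$ and near $t=1$. Moreover,
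\[ c(b,1)-c(b,a'')=\big(c(b,1)-c(b,a)\big)+\big(c(b,a)-c(b,a'')\big)>0, \]
since the two summands exceed $-2\pi m$ and $2\pi m$, respectively. Hence there is a smooth function $\tilde c$ on this band with $\partial_t\tilde c>0$ that agrees with $c$ near $t=a''$ and near $t=1$.

Let $\chi\colon V\to[0,1]$ be compactly supported and equal to $1$ on $C_j$. Deform $c$ linearly to
\[ c_j=(1-\chi)c+\chi\tilde c. \]
Then $\dot c_j>0$ over $C_j$, and also wherever $\dot c>0$. The inequality in (ii) holds for $c$ and for $\tilde c$, hence for $c_j$. This proves (i)--(iii) for $j$.
\end{proof}

This completes the proof of Theorem~\ref{thm:foliated}.

\subsection{Proofs of Theorem~\ref{thm:main} and its corollaries}

\subsubsection{Proof of Theorem~\ref{thm:main}}

It only remains to pass to smooth data. The complex $K$ is a retract of an open subset of a Euclidean space. We pull back $\SD_0$ and $A$ by the retraction, and restrict to $K$ at the end. So we may assume that $K$ is a manifold without boundary.

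Choose closed sets $A_1,A_2$ with $A\subset\Int A_1$ and $A_1\subset\Int A_2$, such that $\SD_0$ is genuine near $A_2$. The Engel condition is open. Therefore a small homotopy, constant near $A$, makes the family smooth in all variables on $X=(M\times K)\setminus A_1$ and keeps it genuine near $A_2$. If $M$ has boundary, we also extend the structure to a thin exterior collar of $X$, keeping it genuine near $A_2\setminus A_1$.

Now apply Theorem~\ref{thm:foliated} to $X$, foliated by the fibers of the projection to $K$, and to its closed subset $A_2\setminus A_1$. The resulting homotopy extends over $A_1$ by the constant one. \hfill$\Box$

\subsubsection{Proof of Corollary~\ref{cor:OT}}

Let $U_1$ and $K_1$ be small closed neighborhoods of $U$ and $K'$. The set $\Delta=\bigcup_k\Delta_k\times\{k\}$ is compact, and $\SD_0$ is genuine near it. (If the formal data are only assumed to agree with the induced data at the points of $\Delta$, we first interpolate between the two near $\Delta$. This changes nothing where they already agree.) Apply Theorem~\ref{thm:main} with
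\[ A=(U_1\times K)\cup(M\times K_1)\cup\Delta. \]
The homotopy is constant on $A$, as required. \hfill$\Box$

\subsubsection{Proof of Corollary~\ref{cor:whe}}

Consider a map $\D^n\to\FEngel(M)$ that restricts to a family of Engel structures on $\partial\D^n$. After a radial reparametrization it is genuine for all parameters near $\partial\D^n$. Theorem~\ref{thm:main} with $A=M\times\partial\D^n$ deforms it into $\Engel(M)$ relative to the boundary. \hfill$\Box$

\end{document}
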